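# Hodge gaps and hypergeometric supercongruences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that truncations of a hypergeometric series of rank $d$ at $N$ and at $pN$ are related, modulo $(pN)^d$, by the crystalline Frobenius of the hypergeometric motive. We deduce the Hodge gap conjecture of Roberts and Rodriguez Villegas for all primes $p>d$, and for all odd primes when the argument is $-1$. Consequences include Mortenson's conjecture modulo $p^5$ and the conjectured congruences modulo $p^{3s}$ for the fourteen rigid hypergeometric Calabi–Yau threefolds. We also prove Zudilin's supercongruence, with its extension modulo $p^{3s}$, for every hypergeometric Ramanujan series for $1/\pi$ with rational argument, at all good primes, including the inert ones.

## 1. Introduction

Let $d\ge2$ and $n=d-1$. Let $\alpha_1,\dots,\alpha_d\in(0,1)$ be rational numbers with least common denominator $m$. Assume that the multiset $\alpha$ is stable modulo $\mathbb Z$ under multiplication by $(\mathbb Z/m)^\times$. In particular it is stable under $\alpha_i\mapsto1-\alpha_i$, so $\sum\alpha_i=d/2$. For $\tau\in\mathbb Q^\times$ put

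$$u_k=\frac{(\alpha_1)_k\cdots(\alpha_d)_k}{k!^d},\qquad F(t)=\sum_{k\ge0}u_kt^k,\qquad S_N(P)=\sum_{k=0}^{N-1}P(k)u_k\tau^k,\qquad F_N=S_N(1).$$

All congruences are in $\mathbb Z_p$, and $v$ is the $p$-adic valuation. If $F_p$ is a unit, then by Dwork [Dw] the ratios $F_{p^s}/F_{p^{s-1}}$ agree modulo $p^s$ with their limit, the *unit root* $\gamma_p$.

At special arguments much stronger congruences are observed, such as those proved and conjectured by Z.-H. Sun [Su]. Roberts and Rodriguez Villegas proposed a general explanation.

**Conjecture** [RRV]. *Let $\tau=\pm1$. Let $A$ be the submotive of the hypergeometric motive with $h^{0,n}(A)=1$, and let $r>0$ be minimal with $h^{r,n-r}(A)=1$. If $p\nmid m$ and $F_p$ is a unit, then $F_{p^s}/F_{p^{s-1}}\equiv\gamma_p\pmod{p^{rs}}$ for all $s\ge1$.*

### Previous results

- Long, Tu, Yui and Zudilin [LTYZ] proved the case $s=1$ for the fourteen rigid Calabi–Yau threefolds, where $d=4$, $\tau=1$ and $r=3$.
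- For $\alpha=(\frac12)^6$ and $\tau=1$, Mortenson conjectured that $F_p$ is congruent modulo $p^5$ to a Fourier coefficient of weight 6. Osburn, Straub and Zudilin [OSZ] proved this modulo $p^3$.
- For $\alpha=(\frac12)^d$, Beukers and Delaygue [BD] proved $F_p\equiv\gamma_p\pmod{p^2}$ when $\tau=(-1)^{d(p-1)/2}$. They conjectured the version modulo $p^{2s}$ for $\tau=\pm1$.
- Zudilin [Zu] conjectured an analogue modulo $p^3$ of every Ramanujan series for $1/\pi$. It is known modulo $p^2$ by Chisholm, Deines, Long, Nebe and Swisher [CDLNS]. Beukers [Be] obtained the modulus $p^3$ at primes split in the CM field, and also treated sums of Sun's type at such primes. Inert primes, and the extensions modulo $p^{3s}$ proposed by Swisher [Sw], had been handled for particular series (see [Zu, GZ]).
- Fu [Fu] recently derived congruences modulo $p^{2s}$ for certain expansion coefficients from a rank two factor of the cohomology.

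### New results

Call a prime $p\nmid 2m$ **good** if

- $\tau$ is a $p$-adic unit,
- $1-\tau$ is zero or a $p$-adic unit, and
- $p>d$ or $\tau=-1$.

Put $\rho=d$ if $\tau\ne1$, and $\rho=d-1$ if $\tau=1$. Let $\Lambda=\mathbb Z_p[x]_{<\rho}$ be the polynomials of degree less than $\rho$, and $H=\Lambda\otimes\mathbb Q_p$.

In §3 the hypergeometric motive is cut out by an idempotent $e$ from the cohomology of a smooth affine $n$-fold $U_\tau$. Its $p$-adic realization is
$$V=eH^n_c(U_{\tau,\overline{\mathbb Q}},\mathbb Q_p).$$
We write $\phi$ for crystalline Frobenius, and give $\mathbb Q_p(-1)$ Hodge–Tate weight 1.

**Theorem 1.** *There is an explicit isomorphism $\iota:\mathbb Q[x]_{<\rho}\to eH^n_{\rm dR}(U_\tau)$ with the following property. For every good $p$, the operator $\psi=\iota^{-1}p^n\phi^{-1}\iota$ preserves $\Lambda$, and*
$$S_{pN}(P)\equiv S_N(\psi P)\pmod{(pN)^d}\qquad(P\in\Lambda,\ N\ge1).$$

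**Theorem 2.** *Let $p$ be good and $1\le r\le d$. Let $A$ be a quotient of $V$ as a representation of $G_{\mathbb Q_p}$. Suppose its Hodge–Tate weights include $0$ and omit $1,\dots,r-1$.*

*(a) We have $F_p\equiv\operatorname{tr}(\phi\mid D_{\rm cris}(A))\pmod{p^r}$.*

*(b) If $F_p$ is a unit, then $\phi$ has exactly one unit eigenvalue on $D_{\rm cris}(A)$, namely $\gamma_p$, and*
$$F_{pN}\equiv\gamma_pF_N\pmod{(pN)^r}\qquad(N\ge1).$$

The submotive in the conjecture is a direct summand of the top weight quotient of the hypergeometric motive, so its realization is a quotient of $V$. Taking $N=p^{s-1}$, we see that **the conjecture holds for all odd $p$ if $\tau=-1$, and for all $p>d$ if $\tau=1$.** We do not treat the finitely many remaining primes.

This conclusion does not depend on the geometric model. The hypergeometric local system is geometrically irreducible, so another model changes $V$ only by a character twist, which does not affect its quotients or their gaps.

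**Corollary 3.**

*(a) Let $\sum a_kq^k=q+20q^3-74q^5-\cdots$ be the newform of weight 6 and level 8. For every odd prime $p$,*
$$\sum_{k=0}^{p-1}\frac{(1/2)_k^6}{k!^6}\equiv a_p\pmod{p^5}.$$
*If $p\ge7$ and $p\nmid a_p$, then $F_{pN}\equiv\gamma_pF_N\pmod{(pN)^5}$, and $\gamma_p$ is the unit root of $T^2-a_pT+p^5$.*

*(b) In each of the fourteen cases with $d=4$ and $\tau=1$, let $\sum a_kq^k$ be the associated newform of weight 4. If $p\ge7$ and $p\nmid a_p$, then $F_{pN}\equiv\gamma_pF_N\pmod{(pN)^3}$, and $\gamma_p$ is the unit root of $T^2-a_pT+p^3$.*

*(c) Let $\alpha=(\frac12)^d$ and $\tau=\pm1$. If $p$ is good and $F_p$ is a unit, then $F_{pN}\equiv\gamma_pF_N\pmod{(pN)^2}$. For $\tau=1$ and $d=3,4,5$ this holds modulo $(pN)^3$.*

Write $\theta=t\,d/dt$.

**Theorem 4.** *Let $d=3$ and $\tau\ne1$. Let $P=a+bx\in\mathbb Z[x]$ with $b\ne0$, and let $D$ be a nonzero integer. Suppose that*
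$$(P(\theta)\widetilde F)(\tau)\in\mathbb Q\cdot\sqrt D/\pi\quad\text{for every analytic continuation $\widetilde F$ of $F$.}\tag{R}$$
*Let $p\nmid D$ be good and $N\ge1$.*

*(a) We have $S_{pN}(P)\equiv\left(\frac{-D}p\right)p\,S_N(P)\pmod{(pN)^3}$.*

*(b) If $F_p$ is a unit, then $F_{pN}\equiv\gamma_pF_N\pmod{(pN)^3}$. Otherwise $F_{pN}\equiv0\pmod{p^2}$ and $F_{p^2N}\equiv p^2F_N\pmod{p^5N^3}$.*

We check in §6 that every hypergeometric Ramanujan series with rational CM argument satisfies (R). For example, the series of Ramanujan and of the Chudnovskys give

$$\sum_{k=0}^{p-1}\frac{(4k)!\,(1103+26390k)}{k!^4\,396^{4k}}\equiv1103\Big(\frac{-2}p\Big)p\pmod{p^3}\qquad(p>29),$$

$$\sum_{k=0}^{p-1}\frac{(6k)!\,(13591409+545140134k)}{(3k)!\,k!^3\,(-640320)^{3k}}\equiv13591409\Big(\frac{-10005}p\Big)p\pmod{p^3}\qquad(p>163).$$

Part (b) concerns CM sums of the kind in Conjectures 2.1–2.12 of [Su].

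### Method

We construct $\psi$ by splitting off the last base-$p$ digit of the summation index and reducing modulo telescoping sums (§2). We then identify it with geometric Frobenius (§3). Finally we compare $v(\det\psi)$ with the Hodge numbers (§4).

The first step is a form of Dwork's $\psi$-operator. For $\alpha=(\frac12)^3$ and $\tau=1$, the digit operator, its reduction and a special case of Lemma 6 appear in work of Zheng [Zh], who computes its spectrum by Gauss sums. Our varieties are open subsets of Asakura's hypergeometric schemes [As]. The index argument in §4 comes from Fontaine–Laffaille theory [FL].

## 2. The elementary congruence

From now on $p$ is good. For $0\le k<\rho$ put
$$h(k)=\begin{cases}k+1&\text{if $\tau=1$ and $k>d/2-1$,}\\ k&\text{otherwise.}\end{cases}$$

For $a\in\mathbb Z_p$ write $a=p(a'-1)+\bar a$ with $\bar a\in\{1,\dots,p\}$. Then $\alpha_i'\in(0,1)$ and $p\alpha_i'\equiv\alpha_i\pmod{\mathbb Z}$. So $\alpha'$ is a rearrangement of $\alpha$.

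**Lemma 5.** *For $a\in\mathbb Z_p$ and $0\le\nu<p$ there is $G_{a,\nu}\in\mathbb Z_p[[X]]$ such that*
$$\frac{(a)_{pk+\nu}}{(pk+\nu)!}=G_{a,\nu}(pk)\,\frac{(a')_k}{k!}\qquad(k\ge0).$$
*Moreover $G_{a,\nu}(X)\equiv E_a(X+\nu)$ modulo $(p,X^{p-1})$, where $E_a(X)=\prod_{0<j<\bar a}(1+X/j)$.*

*Proof.* First let $a$ be a positive integer, so that $(a)_k/k!=\prod_{0<j<a}(1+k/j)$. Separating the $j$ divisible by $p$ gives the identity, with
$$G_{a,\nu}(X)=\frac{(a+X)_\nu}{(1+X)_\nu}\prod_{0<j<a,\ p\nmid j}\Big(1+\frac Xj\Big)\in\mathbb Z_p[[X]].$$
Each full block of $p-1$ factors is $1-X^{p-1}$ modulo $p$. Also $E_a(X)(\bar a+X)_\nu/(1+X)_\nu=E_a(X+\nu)$. This gives the congruence.

For general $a$, approximate by positive integers and pass to a convergent subsequence in the compact ring $\mathbb Z_p[[X]]$. ∎

For $P\in\Lambda$ define
$$\mathcal TP(x)=\tau^{(p-1)x}\sum_{\nu=0}^{p-1}\tau^\nu P(px+\nu)\prod_{i=1}^dG_{\alpha_i,\nu}(px)=\sum_{k\ge0}b_kx^k,$$
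where $\tau^{(p-1)x}=\exp(x\log\tau^{p-1})$. Since $\log\tau^{p-1}\in p\mathbb Z_p$, we have
$$v(b_k)\ge k-v(k!),\qquad\text{and}\qquad v(b_k)\ge k\ \text{ if }\tau=\pm1.\tag1$$
By Lemma 5,
$$S_{pN}(P)=S_N(\mathcal TP).\tag2$$

**Lemma 6.** *If $\tau=1$ and $d/2-1<k\le p-2$, then $v(b_k)\ge k+1$.*

*Proof.* Put $R=P\prod_iE_{\alpha_i}\in\mathbb F_p[X]$. Since $\overline{1-a}=p+1-\bar a$, we have $\deg R\le d-2+d(p-1)/2$. By Lemma 5,
$$\sum_kb_kp^{-k}X^k\equiv\sum_{\nu\in\mathbb F_p}R(X+\nu)\pmod{(p,X^{p-1})}.$$
The right side is translation invariant, so it equals $W(X^p-X)$ for some polynomial $W$. Its degree is at most $\deg R-(p-1)$, because $\sum_\nu\nu^i=0$ for $0\le i<p-1$. As $p>d$, it follows that
$$\deg W\le(d/2-1)(1+1/p)<(d-1)/2.$$
Hence $\deg W\le d/2-1$. Since $W(X^p-X)\equiv W(-X)\pmod{X^{p-1}}$, the lemma follows. ∎

Put $\Pi(x)=\prod_i(x+\alpha_i)$ and
$$\Delta Q(x)=\tau\,\Pi(x)Q(x+1)-x^dQ(x).$$
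The recurrence $(k+1)^du_{k+1}=\Pi(k)u_k$ gives
$$S_N(\Delta Q)=N^du_N\tau^NQ(N).\tag3$$
The polynomial $\Delta(x^j)$ has degree $j+\rho$. Its leading coefficient is $\tau-1$ if $\tau\ne1$, and $j+d/2$ if $\tau=1$. So there are unique polynomials $R_k,Q_k$ with
$$x^k=R_k+\Delta Q_k,\qquad\deg R_k<\rho.$$
Here $Q_k=0$ for $k<\rho$, and $\deg Q_k=k-\rho$ otherwise.

**Lemma 7.** *For $k\ge\rho$, all coefficients of $b_kR_k$ and $b_kQ_k$ have valuation at least $\max(d,k/2)$.*

*Proof.* Suppose $\tau\ne1$. Then $R_k$ and $Q_k$ are integral, and (1) gives $v(b_k)\ge k/2$. If $\tau=-1$ or $k<p$, then $v(b_k)\ge k\ge d$. Otherwise $k\ge p>d$, and
$$v(b_k)\ge k-\frac{k-1}{p-1}\ge p-1\ge d.$$

Suppose $\tau=1$, and put $j=k-d+2\ge1$. Successive elimination of leading terms shows that $(d/2)_jR_k$ and $(d/2)_jQ_k$ are integral. Let $\kappa=v((d/2)_j)$.

We claim that $\kappa\le j/2$. For $j=1$ we have $\kappa=0$. For $j\ge2$ we use $v(M!)\le(M-1)/(p-1)$.

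- If $d$ is even, $(d/2)_j$ divides $(d/2+j-1)!$. So $\kappa\le(d/2+j-2)/(p-1)\le j/2$.
- If $d$ is odd, $2^j(d/2)_j$ divides $(d+2j-2)!$, and $p-1\ge d+1\ge4$. So $\kappa\le(d+2j-3)/(p-1)\le j/2$.

Thus $v(b_k)-\kappa\ge k/2$. It remains to show $v(b_k)-\kappa\ge d$.

For $j\ge3$ this follows from $\kappa\le\lfloor j/2\rfloor\le j-2$. For $j=1$ it is Lemma 6 with $k=d-1$. For $j=2$ we have $k=d$, and $\kappa=0$ unless $p=d+2$. In that case $\kappa=1$, and Lemma 6 applies again. ∎

Until the end of §3 we *define* $\psi$ by
$$\psi P=\sum_kb_kR_k.$$
Put $Q=\sum_kb_kQ_k$. This series is overconvergent (its radius of convergence exceeds 1) and has coefficients in $p^d\mathbb Z_p$. We have
$$\mathcal TP=\psi P+\Delta Q.\tag4$$
Since $u_N\in\mathbb Z_p$, equations (2)–(4) give
$$S_{pN}(P)\equiv S_N(\psi P)\pmod{(pN)^d}.\tag5$$
By (1) and Lemmas 6 and 7,
$$\psi\Lambda\subseteq\bigoplus_{k<\rho}p^{h(k)}\mathbb Z_p\,x^k.\tag6$$

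## 3. Identification with the motive

### 3.1 De Rham cohomology

Over $\mathbb Z[1/m]$, put $z_i=1-y_i^m$. Let $Y\subset\mathbb A^d$ be the open set where all $y_i$ and $z_i$ are invertible. The map $f=z_1\cdots z_d:Y\to\mathbb G_m$ is smooth. Its fibre $U_t$ is étale over the torus $z_1\cdots z_d=t$, also when $t=1$. Put
$$\Omega=\frac{dz_2}{z_2}\wedge\dots\wedge\frac{dz_d}{z_d},\qquad\theta_i=z_i\frac\partial{\partial z_i},\qquad\lambda_\beta=\prod_iy_i^{-m\beta_i}=\prod_i(1-z_i)^{-\beta_i},$$
where $\beta$ runs through the distinct rearrangements of $\alpha$.

The group $\mu_m^d\rtimes\mathfrak S_d$ acts on $U_t$. Permutations multiply $\Omega$ by their sign, and $\mu_m^d$ acts on $\lambda_\beta$ by a character $\chi_\beta$. Let $e$ be the projector onto the sum of the $\chi_\beta$-eigenspaces, composed with antisymmetrization under $\mathfrak S_d$. By our assumption on $\alpha$, the idempotent $e$ has rational coefficients, is defined over $\mathbb Q$, and equals its transpose. After extending scalars, its image projects isomorphically onto each $\chi_\beta$-eigenspace.

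Let $\mathcal D=\mathbb Q[t^{\pm1}]\langle\theta\rangle$ and $L=\theta^d-t\,\Pi(\theta)$. The $\chi_\beta$-part of the Gauss–Manin complex of $f$ is the multiplicative convolution of the rank one modules generated by the $(1-z)^{-\beta_i}$. By Katz [Ka, 3.2.1 and 5.3.1], it is concentrated in the middle degree and is isomorphic there to $\mathcal D/\mathcal DL$, which is absolutely irreducible.

The vector fields $\theta_i-\theta_1$ are tangent to $U_t$, and $((\theta_i-\theta_1)g)\Omega$ is exact for every function $g$. The operator $\theta$ sends $[g\Omega]$ to $[(\theta_ig)\Omega]$, for any $i$. We also have
$$\theta_1\cdots\theta_d\,\lambda_\beta=f\prod_i(\theta_i+\beta_i)\,\lambda_\beta.\tag7$$
Hence $L$ kills $[\lambda_\beta\Omega]$.

For small $t$, let $\Gamma$ be the cycle $|z_i|=|t|^{1/d}$ on the sheet where all $y_i$ are near 1. Then
$$\int_\Gamma\lambda_\beta\Omega=(2\pi i)^nF(t).\tag8$$
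So $[\lambda_\beta\Omega]$ is nonzero, and it generates the module with annihilator $\mathcal DL$.

Now take the fibre at $\tau$. Multiplication by $t-\tau$ is injective on $\mathcal D/\mathcal DL$. Its cokernel is $\mathbb Q[x]/\Delta\mathbb Q[x]$ with $x=\theta$, because
$$Q(\theta)L=\theta^dQ(\theta)-t\,\Pi(\theta)Q(\theta+1).$$
Thus $eH^i_{\rm dR}(U_\tau)=0$ for $i\ne n$, and we obtain an isomorphism
$$\iota:\mathbb Q[x]_{<\rho}\longrightarrow eH^n_{\rm dR}(U_\tau),\qquad\iota(P)=\sum_\beta\big[(P(\theta_1)\lambda_\beta)\,\Omega\big].$$
We write $\omega=\sum_\beta\lambda_\beta\Omega$, so that $\iota(1)=[\omega]$.

For a prime $\ell\equiv1\pmod m$ of good reduction, the Lefschetz trace formula shows that geometric Frobenius on $V$ has trace
$$(-1)^n\sum_{z_1\cdots z_d=\tau}\ \prod_i\xi^{(\ell-1)\alpha_i}(1-z_i),\tag9$$
where $\xi$ generates the character group of $\mathbb F_\ell^\times$. This is the usual finite hypergeometric sum.

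### 3.2 Compactification

**Lemma 8.** *Over $\mathbb Z_{(p)}$, the scheme $U_\tau$ is the complement of a relative normal crossings divisor in a smooth projective scheme $\overline U$. On the generic fibre, $\omega$ has at most logarithmic poles, and it is regular unless $(d,\tau)=(2,1)$.*

*Proof.* Let $Z\subset(\mathbb P^1)^d$ be the divisor where some $y_i$ lies in $\mu_m\cup\{\infty\}$. Let $Z'$ be its union with the divisors $y_i=0$. Locally, $f$ is a unit times a Laurent monomial in equations of the branches of $Z$. A regular projective subdivision of the cone complex of $Z$ therefore gives a smooth toroidal modification on which $f$ is a morphism to $\mathbb P^1$.

As a section of $\Omega^1(\log Z')$, the form
$$\frac{df}f=-\sum_i\frac{my_i^m}{1-y_i^m}\,\frac{dy_i}{y_i}$$
vanishes only at the origin $y=0$, where $f=1$. The same holds after the modification, which is log étale. So away from the origin, the fibre $f=\tau$ is smooth and transverse to every boundary stratum.

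If $\tau=1$, we also blow up the origin. The projectivized tangent cone $\sum y_i^m=0$ is smooth and transverse to the coordinate strata. This constructs $\overline U$.

There are three kinds of boundary component.

- Along $y_i=0$, the form $\Omega$ vanishes to order $m-1\ge m\beta_i$.
- Along a component over $Z$, the orders of the $z_i$ sum to zero and are not all zero. So some $y_i$ has a pole, while none vanishes. Thus $\lambda_\beta$ vanishes, and $\Omega$ has at most a simple pole.
- Along the exceptional divisor over the origin, $\lambda_\beta\Omega$ vanishes as a logarithmic form to order at least $m(d-1)-md/2$. This is zero for $d=2$ and positive for $d>2$. ∎

A regular $n$-form restricts to zero in the cohomology of the boundary, so its class comes from $H^n_c$. By irreducibility, $eH^n_c(U_t)\to eH^n(U_t)$ is then an isomorphism for $t\ne1$. These spaces form a polarized variation of Hodge structure of weight $n$.

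We use the following standard consequence of the first assertion of Lemma 8 [Fa, Sh]. The representation $H^n(U_{\tau,\overline{\mathbb Q}_p},\mathbb Q_p)$ is crystalline. Its $D_{\rm cris}$ is, functorially, $H^n_{\rm dR}(U_\tau/\mathbb Q_p)$ with Deligne's Hodge filtration $\mathrm{Fil}^\bullet$. Its Frobenius is that of the Monsky–Washnitzer cohomology of $U_\tau\bmod p$, to which de Rham cohomology maps isomorphically.

### 3.3 Frobenius: proof of Theorem 1

By (5) and (6), it suffices to show $\iota\psi=p^n\phi^{-1}\iota$.

Lift Frobenius to the weak completion of $Y$ by
$$\sigma z_i=c_iz_i^p,\qquad\sigma y_i=y_i^p\left(\frac{1-c_iz_i^p}{(1-z_i)^p}\right)^{1/m},$$
where $c_1=\tau^{1-p}$ and $c_i=1$ for $i>1$. This lift preserves $U_\tau$, and $\sigma\Omega=p^n\Omega$.

The trace of $\sigma$ defines an operator $\Psi$ on overconvergent forms on $U_\tau$ which induces $p^n\phi^{-1}$ [MW]. Since $U_\tau$ is étale over the torus, the trace is computed on monomials. For $0\le\nu_i<p$,
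$$\Psi\big(z_1^{\nu_1}\cdots z_d^{\nu_d}\,\sigma(g)\,\Omega\big)=\begin{cases}\tau^\nu g\,\Omega&\text{if }\nu_1=\dots=\nu_d=\nu,\\0&\text{otherwise.}\end{cases}\tag{10}$$

The function $\theta_i^k(1-z_i)^{-a}$ is $(1-z_i)^{-a}$ times an integral polynomial of degree at most $k$ in $y_i^{-m}$. Hence overconvergent power series in the $\theta_i$ send $\lambda_\beta$ to overconvergent functions. In $\mathbb Q_p[y_i^{\pm1}]^\dagger$ we have, for any polynomial $P_i$,
$$P_i(\theta_i)(1-z_i)^{-\beta_i}=\sum_{\nu=0}^{p-1}z_i^\nu\,\sigma\Big(c_i^{-\theta_i}P_i(p\theta_i+\nu)\,G_{\beta_i,\nu}(p\theta_i)\,(1-z_i)^{-\beta_i'}\Big).$$
Indeed, expansion in powers of $z_i$ at $y_i=1$ is injective, and the two expansions agree by Lemma 5.

Multiply these identities, with $P_1=P$ and $P_i=1$ for $i>1$, and apply (10). We get
$$\Psi\big((P(\theta_1)\lambda_\beta)\Omega\big)=\big(g(\theta_1,\dots,\theta_d)\lambda_{\beta'}\big)\Omega,$$
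where
$$g=\tau^{(p-1)x_1}\sum_\nu\tau^\nu P(px_1+\nu)\prod_iG_{\beta_i,\nu}(px_i).$$

An overconvergent series vanishing on the diagonal has the form $\sum_i(x_i-x_1)g_i$ with $g_i$ overconvergent, so it contributes an exact form. The class above therefore depends only on $g(x,\dots,x)$, which is $\mathcal TP=\psi P+\Delta Q$.

Finally, $\Delta Q$ is the restriction to the diagonal of
$$\tau Q(x_1+1)\prod_i(x_i+\beta_i')-Q(x_1)\prod_ix_i.$$
By (7), the corresponding operator applied to $\lambda_{\beta'}$ vanishes on $U_\tau$. Summing over $\beta$ gives $\Psi\iota(P)=\iota(\psi P)$. ∎

### 3.4 The Hodge filtration

**Lemma 9.** *For $k<\rho$ we have $\iota(x^k)\in\mathrm{Fil}^{\,n-h(k)}$.*

*Proof.* For $\tau\ne1$, this follows from Lemma 8 and Griffiths transversality.

For $\tau=1$ we use the following fact.

> Let $\Theta\in\mathcal D$ have order at most $j$. Suppose that $\Theta g$ grows at most logarithmically at $t=1$ for every solution $g$ of $Lg=0$. Then the restriction of $\Theta\omega$ to $U_1$ lies in $\mathrm{Fil}^{\,n-j}$.

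To see this, note that $\Theta\omega$ is a section of $\mathrm{Fil}^{\,n-j}$ for $t\ne1$. The growth condition says that it lies in Deligne's canonical extension. So it defines an element of $\mathrm{Fil}^{\,n-j}$ of the unipotent part of the limit mixed Hodge structure.

The specialization map from $H^n_c(U_1)$ to the nearby cycles of $R^nf_!\mathbb Q$ is a morphism of mixed Hodge structures [Sa, §2]. Under Poincaré duality it moves a compact cycle $\Gamma_1\subset U_1$ to a cycle $\Gamma_t\subset U_t$. Since $\Theta\omega$ is represented by a form regular on $Y$, we have $\int_{\Gamma_t}\Theta\omega\to\int_{\Gamma_1}\Theta\omega$. So the transpose of specialization sends our element to $\Theta\omega|_{U_1}$, which proves the fact.

By the classical local theory of $L$, every solution near $t=1$ has the form $g_1+(1-t)^{d/2-1}g_2$ with $g_1,g_2$ holomorphic, where the second term carries an extra factor $\log(1-t)$ if $d$ is even. So for $k\le d/2-1$ we may take $\Theta=\theta^k$.

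Now let $d/2-1<k\le d-2$. Put $j=d-1-k$, so that $1\le j<d/2$. Write $\Pi(x-1)=x^jB(x)+C(x)$ with $\deg C<j$, and put
$$\Theta=\theta^{d-j}-B(\theta)\,t=\theta^{d-j}-t\,B(\theta+1).$$
This operator has order $k+1$. Since $L=\theta^d-\Pi(\theta-1)\,t$, every solution $g$ satisfies $\theta^j(\Theta g)=C(\theta)(tg)$. Thus $\Theta g$ is a combination of iterated integrals of the integrable function $tg$, plus a polynomial in $\log t$. In particular it is bounded at $t=1$.

The restriction of $\Theta\omega$ to $U_1$ is the image under $\iota$ of
$$x^{d-j}-B(x+1)=-(d/2-j)\,x^k+\text{lower terms}.$$
It lies in $\mathrm{Fil}^{\,n-k-1}$, and induction on $k$ finishes the proof. ∎

## 4. Proof of Theorem 2

Poincaré duality and Theorem 1 identify $H$ with the dual of $D_{\rm cris}(V)$, and $\psi$ with the transpose of $\phi$. Put $H_j=\iota^{-1}\mathrm{Fil}^{\,n-j}$. This is an increasing filtration with $H_{-1}=0$.

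For a subspace $B\subseteq H$, call the jumps of the filtration $B\cap H_j$ the *weights* of $B$, and let $t(B)$ be their sum with multiplicity. A quotient $A$ of $V$ gives a $\psi$-stable subspace $B=D_{\rm cris}(A)^\vee$, whose weights are the Hodge–Tate weights of $A$. The Newton and Hodge polygons of a crystalline representation have the same endpoints, so
$$v(\det\psi|_B)=t(B).\tag{11}$$

Apply this to $B=H$. By (6) and Lemma 9,
$$\sum_kh(k)\le v(\det\psi)=t(H)=\sum_{j\ge0}\operatorname{codim}H_j\le\sum_kh(k).$$
Equality holds throughout. Hence
$$H_j=\operatorname{span}\{x^k:h(k)\le j\},\qquad\psi\Lambda=\sum_jp^j(\Lambda\cap H_j).\tag{12}$$

**Lemma 10.** *Let $B\subseteq H$ be $\psi$-stable and satisfy (11). Suppose its weights include $0$ and omit $1,\dots,r-1$. Then $M=B\cap\Lambda$ satisfies*
$$1\in\psi M\subseteq\mathbb Z_p\cdot1+p^rM.$$

*Proof.* Since $\psi$ is bijective on $H$ and on $B$, equation (12) gives
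$$\psi M=B\cap\psi\Lambda\supseteq\sum_jp^j(M\cap H_j).$$
The lattice on the right has index $p^{t(B)}$ in $M$. By (11), so does $\psi M$. Hence the two are equal. Finally, $M\cap H_j=\mathbb Z_p\cdot1$ for $0\le j<r$. ∎

Take $B=D_{\rm cris}(A)^\vee$, and write $\psi1\equiv c\cdot1\pmod{p^rM}$. The polynomial $1$ is part of a basis of $M$, so Lemma 10 gives $\operatorname{tr}(\psi|_B)\equiv c\pmod{p^r}$. Theorem 1 with $N=1$ gives
$$F_p\equiv(\psi1)(0)\equiv c\pmod{p^r}.$$
This proves (a).

Suppose that $c$ is a unit. Modulo $p$, the operator $\psi|_M$ has rank one and nonzero trace. By Hensel's lemma it has a unique unit eigenvalue $\gamma$, and there is a surjection $\varepsilon:M\to\mathbb Z_p$ with $\varepsilon\psi=\gamma\varepsilon$.

Since $\varepsilon(\psi M)=\mathbb Z_p$, Lemma 10 shows that $\varepsilon(1)$ is a unit. Thus $M=\mathbb Z_p\cdot1\oplus M_1$, where $M_1=\ker\varepsilon$. Both $\psi M_1$ and $\psi1-\gamma$ lie in $M_1\cap(\mathbb Z_p\cdot1+p^rM)=p^rM_1$. That is,
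$$\psi M_1\subseteq p^rM_1,\qquad\psi1-\gamma\in p^rM_1.$$

The first inclusion, Theorem 1 and induction on $v(N)$ give $S_N(M_1)\subseteq N^r\mathbb Z_p$ for all $N$. Here we use $r\le d$. The second then gives
$$F_{pN}-\gamma F_N\equiv S_N(\psi1-\gamma)\equiv0\pmod{(pN)^r}.$$
In particular $\gamma=\lim F_{p^s}/F_{p^{s-1}}=\gamma_p$. This proves (b). ∎

## 5. Proof of Corollary 3

For a newform $g=\sum a_jq^j$ of weight $k$ with rational coefficients and trivial character, let $V_g$ be its $p$-adic representation. It is irreducible and self-dual up to twist, with Hodge–Tate weights $0$ and $k-1$. If $p$ does not divide the level, its crystalline Frobenius has characteristic polynomial $T^2-a_pT+p^{k-1}$ [Sc].

**(a)** Let $g_6$ and $g_4$ be the newforms of level 8 and weights 6 and 4. By Frechette–Ono–Papanikolas [FOP] and Ahlgren–Ono [AO], the sum (9) equals
$$a_\ell(g_6)+\ell\,a_\ell(g_4)+\Big(\frac{-1}\ell\Big)\ell^2.$$
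By Chebotarev's theorem, the constituents of $V$ are $V_{g_6}$, $V_{g_4}(-1)$ and a character of weight 4.

Let $I$ be the image of $V$ in $eH^5(U_{1,\overline{\mathbb Q}},\mathbb Q_p)$. It is pure of weight 5 and self-dual up to twist. By Lemma 8 its de Rham realization contains $[\omega]$, so it has the Hodge–Tate weight 5. Hence its constituents are $V_{g_6}$ and possibly $V_{g_4}(-1)$.

As $I$ has length at most two, $V_{g_6}$ is a subrepresentation or a quotient of $I$. By self-duality it is a quotient in either case. Theorem 2 with $A=V_{g_6}$ and $r=5$ now proves all the assertions for $p\ge7$.

For $p=3$ and $p=5$, the sum $F_p$ is congruent modulo $p^6$ to $1+2^{-6}+(3/8)^6$. This number is $20$ modulo $3^5$ and $-74$ modulo $5^5$, as required.

**(b)** Let $g$ be the newform. Its level is divisible only by primes at most 5. By [LTYZ, Theorem 2], the sum (9) equals $a_\ell+\chi(\ell)\ell$ for a character $\chi$ of order at most 2.

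So the top weight quotient $A$ of $V$ has the same semisimplification as $V_g$ over $\mathbb Q(\mu_m)$. Its Hodge–Tate weights are therefore 0 and 3, and Theorem 2 applies with $r=3$.

It also follows that $\gamma_p$ differs from the unit root of $T^2-a_pT+p^3$ by a root of unity in $\mathbb Z_p$. By [LTYZ, Theorem 1] we have $\gamma_p\equiv F_p\equiv a_p\pmod p$, so this root of unity is 1.

**(c)** Choose $c$ with $c^2=(-1)^d\tau$. If $c\notin\mathbb Q_p$, then $p\mid F_p$ by [BD, Corollary 2.4]. So we may assume $c\in\mathbb Q_p$.

Here $V$ is the odd part of $H^n_c$ of the double cover $y^2=\prod(1-z_i)$, $y\ne0$, over the torus $\prod z_i=\tau$. This cover has the automorphism $(z_i,y)\mapsto(1/z_i,\,y/c)$, defined over $\mathbb Q_p$.

Under $z\mapsto1/z$, the operator $z\,d/dz$ changes sign, and $(1-z)^{-1/2}$ is multiplied by a constant times $z^{1/2}$. So the automorphism acts on $H$ by
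$$P(x)\longmapsto(-1)^nc\,P(-x-\tfrac12).$$
Its eigenvalues lie in $\mathbb Q_p$. Hence $V$ has a $G_{\mathbb Q_p}$-stable direct summand corresponding to the polynomials that are even in $x+\frac14$.

By (12), the weights of this summand are the $h(k)$ with $k<\rho$ even. They omit 1. They also omit 2 if $\tau=1$ and $d=3,4,5$. Now apply Theorem 2. ∎

## 6. Ramanujan series

### Condition (R) for the classical series

Let $\alpha=(\frac12,s,1-s)$ with $s\in\{\frac12,\frac13,\frac14,\frac16\}$. We recall how Ramanujan series arise (see [Be, §1]).

There is a modular function $t(w)$ for a subgroup of $\mathrm{PGL}_2(\mathbb Q)$ under which $F(t(w))$ transforms with weight 2, up to sign. Hence every continuation of $F$ has the form $q(w)F$, with $q\in\mathbb Q[w]$ of degree at most 2.

A Ramanujan series is obtained by taking $w$ imaginary quadratic, $\tau=t(w)$, and $P=a+bx$ with
$$-\frac ab=\frac{\theta F}F+\frac{2\,\theta w}{w-\bar w}\quad\text{at }t=\tau.$$
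For this $P$, the product rule gives, at $t=\tau$,
$$P(\theta)(q(w)F)=\Big(q(w)-\frac{w-\bar w}2\,q'(w)\Big)P(\theta)F.$$
For $q=1,w,w^2$ the factor in brackets is $1$, $\operatorname{Re}w$, $|w|^2$ respectively, and these are rational. So if the series sums to a rational multiple of $\sqrt D/\pi$, then (R) holds.

### Proof of Theorem 4

**(a)** By irreducibility, the monodromy translates of $e\Gamma$ span $eH_2(U_\tau(\mathbb C),\mathbb Q)$. By (8) and (R), all periods of
$$\eta=\iota(P)/\sqrt{-D}$$
lie in $2\pi i\,\mathbb Q$. Also $\eta\in\mathrm{Fil}^1$ by Lemma 9.

Since $eH^2(U_\tau)$ is pure of weight 2, the class $\eta$ comes from $H^2(\overline U)$. Polarizable Hodge structures are semisimple, so it is the restriction of a rational $(1,1)$-class. By the Lefschetz $(1,1)$-theorem, $\eta$ is the de Rham class of a $\mathbb Q$-divisor.

We may take this divisor to be defined over $\overline{\mathbb Q}$. Averaging its conjugates, we may take it to be defined over $K=\mathbb Q(\sqrt{-D})$, because $\eta$ is defined over $K$.

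The prime $p$ is unramified in $K$. The divisor extends to the smooth model over the integers of a completion of $K$ above $p$, and Frobenius multiplies its crystalline Chern class by $p$. Frobenius is semilinear and sends $\sqrt{-D}$ to $\left(\frac{-D}p\right)\sqrt{-D}$. Hence $\phi\,\iota(P)=\left(\frac{-D}p\right)p\,\iota(P)$, and so
$$\psi P=\Big(\frac{-D}p\Big)p\,P.$$
Theorem 1 now gives (a).

**(b)** Cup product gives a nondegenerate symmetric form on the three-dimensional space $H$. It satisfies $\langle\psi\,\cdot,\psi\,\cdot\rangle=p^2\langle\cdot,\cdot\rangle$ and $H_0^\perp=H_1=\operatorname{span}(1,P)$. The plane $H_1$ cannot be totally isotropic, so $\langle P,P\rangle\ne0$.

Therefore $B=P^\perp$ is a nondegenerate $\psi$-stable plane containing the isotropic vector $1$. Its weights are 0 and 2, and $v(\det\psi|_B)=3-1=2$. So Lemma 10 applies with $r=2$. The plane $B$ has exactly two isotropic lines, and $\psi$ permutes them.

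Suppose $\psi$ fixes both lines. Then $\psi1$ is a constant, and it is a unit because $1\in\psi M$. Theorem 1 shows that $F_p$ is a unit, that this constant is $\gamma_p$, and that $F_{pN}\equiv\gamma_pF_N\pmod{(pN)^3}$.

Suppose $\psi$ exchanges the lines. Then $\psi|_B$ has trace 0 and square $p^2$. By Lemma 10 and the trace computation in §4, we have $\psi1=p^2P^*$ with $P^*\in M$. It follows that $\psi P^*=1$. Theorem 1 gives $F_{pN}\equiv0\pmod{p^2}$ and
$$F_{p^2N}\equiv p^2S_{pN}(P^*)\equiv p^2F_N\pmod{p^5N^3}.\qquad∎$$
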